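\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\bm}{{\bf m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\II}{{\cal I}}
\newcommand{\TT}{{\cal T}}
\def\eps{\varepsilon}
\def\diam{{\rm diam\,}}
\def\proof{\noindent{\bf Proof. }}
\def\cq{\hfill$\square$\medskip}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{defn}{Definition}

\title{On the topology of scaling limits of random planar maps with
prescribed degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the topological phase transition for scaling limits of uniform
bipartite planar maps with arbitrary face degrees. Let
$\theta_1\geq\theta_2\geq\cdots$ be the limiting normalized degrees and
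$\theta_0$ the Brownian component. If $\theta_0>0$ or
$\sum_i\theta_i^{3/2}=\infty$, every limit is a sphere with finitely
many holes or a Sierpi\'nski carpet. Otherwise, every limit has a cut
point. We cap the faces with disks, show that the resulting spheres
converge $1$-regularly, and decide by a peeling argument whether the
caps touch.
\end{abstract}

\section{Introduction}

Le Gall \& Paulin \cite{LGP} proved that scaling limits of random
quadrangulations are homeomorphic to the sphere. Miermont \cite{Mie}
found a second proof, resting on a theorem of Whyburn: a limit of
spheres is a sphere provided that no small loop cuts off a large
region. Bettinelli \cite{Bet12,Bet15} carried this method over to
positive genus and to quadrangulations with a boundary. Maps with many
macroscopic faces have a different geometry. The first examples were
the stable maps of Le Gall \& Miermont \cite{LGM}, indexed by
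$\alpha\in(1,2)$. Curien, Miermont \& Riera \cite{CMR} showed that they
converge, that the limit is a Sierpi\'nski carpet if $\alpha\geq3/2$
(the dilute phase), and that its faces touch if $\alpha<3/2$ (the dense
phase). Marzouk \cite{Mar1,Mar2} constructed subsequential limits for
\emph{all} sequences of even face degrees, and Kortchemski \& Marzouk
\cite{KM} studied the related L\'evy maps. It is observed in \cite{Mar1}
that a macroscopic face must create a hole or a pinch point. To our
knowledge, which of the two occurs was known only for Brownian surfaces
with a boundary and for stable maps.

This paper answers the question for every degree sequence. Following the
idea of \cite{Mie}, we first show that the limit becomes a sphere once
its faces are capped with disks. The absence of bottlenecks comes here
from an exact formula of Bouttier, Guitter \& Miermont \cite{BGM1,BGM2}.
It then remains to decide whether the boundaries of the caps are
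disjoint simple curves. The analysis of \cite{CMR} relies on the
self-similarity and the Markov structure of stable processes, which are
not available to us. We work instead on the discrete maps, with Budd's
peeling process \cite{Bud,Cur}.

For each $n$, let $f_{n,1}\geq f_{n,2}\geq\cdots$ be a finite sequence of
positive integers, completed by zeros. Let $\bm_n$ be uniform among
rooted planar maps whose faces have degrees $2f_{n,i}$. We assume that
$$\sigma_n^2:=\sum_if_{n,i}(f_{n,i}-1)\longrightarrow\infty\, ,\qquad
\frac{f_{n,i}}{\sigma_n}\longrightarrow\theta_i\quad(i\geq1)\, .$$
The second condition always holds along a subsequence. We set
$$\theta_0=\Big(1-\sum_{i\geq1}\theta_i^2\Big)^{1/2}\, ,\qquad
\II=\{i\geq1:\theta_i>0\}\, .$$
By \cite{Mar1}, the vertex sets of the maps $\bm_n$, with the graph
distance divided by $\sqrt{\sigma_n}$, form a tight sequence for the
Gromov-Hausdorff topology.

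\begin{thm}\label{main}
Let $X$ be a limit in distribution of these spaces along a subsequence.
The following holds almost surely.
\begin{enumerate}
\item[{\rm(i)}] $X$ is homeomorphic to the complement in $\Sp^2$ of
disjoint open topological disks indexed by $\II$.
\item[{\rm(ii)}] If $\theta_0>0$ or $\sum_{i\geq1}\theta_i^{3/2}=\infty$,
then $X$ is homeomorphic to the sphere with $\#\II$ holes when $\II$ is
finite, and to the Sierpi\'nski carpet when $\II$ is infinite.
\item[{\rm(iii)}] If $\theta_0=0$ and
$\sum_{i\geq1}\theta_i^{3/2}<\infty$, then $X$ has a cut point. In
particular it is homeomorphic to none of the spaces in {\rm(ii)}.
\end{enumerate}
\end{thm}

\noindent{\bf Remarks. }

\noindent$\bullet$ A Boltzmann map is uniform given its degrees. For
stable maps, $\theta_0=0$ and $\theta_i$ is of order $i^{-1/\alpha}$, so
the criterion is the condition $\alpha\geq3/2$ of \cite{CMR}, critical
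case included. The same threshold had appeared in peeling and boundary
computations for stable maps \cite{BC,Ric}. When the $\theta_i$ are
proportional to the jumps of a L\'evy process with L\'evy measure $\pi$
on a bounded interval, the series diverges exactly when
$\int_0^1x^{3/2}\pi(dx)$ does.

\medskip

\noindent$\bullet$ No regularity is required of $(\theta_i)$, nor of the
microscopic faces. The condition bears on the limit only: in case (iii),
the sums $\sum_i(f_{n,i}/\sigma_n)^{3/2}$ may well tend to infinity.

\medskip

\noindent$\bullet$ We do not address the uniqueness of the law of $X$,
nor its homeomorphism type in case (iii).

\bigskip

Besides classical facts, we use two theorems of Whyburn and
Propositions \ref{marz} and \ref{bgm}, which are quoted from the
literature. No continuum encoding of $X$ is needed.

\section{Hausdorff convergence and regularity}

\begin{defn}
Let $Y_n\to Y$ for the Hausdorff distance, all these sets being closed in
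a compact metric space. The convergence is \emph{$1$-regular} if for each
$\eps>0$ there is $\delta>0$ with the following properties for all large
$n$. Points of $Y_n$ at distance at most $\delta$ are joined in $Y_n$ by a
path of diameter at most $\eps$, and loops of $Y_n$ of diameter at most
$\delta$ are contractible in subsets of $Y_n$ of diameter at most $\eps$.
\end{defn}

As noted in \cite{Mie}, this implies the original homological notion.

\begin{thm}[\cite{Why1}, see {\cite[Theorem 6]{Beg}}]\label{why1}
A $1$-regular limit of topological $2$-spheres is a $2$-sphere or a point.
\end{thm}

\begin{thm}[\cite{Why2}]\label{why2}
Let $U_1,U_2,\ldots$ be Jordan domains of $\Sp^2$ with disjoint closures,
with diameters tending to $0$, and with dense union. Then
$\Sp^2\setminus\bigcup_iU_i$ is homeomorphic to the Sierpi\'nski carpet.
\end{thm}

\section{Maps with prescribed degrees}

We usually drop the index $n$. Collapsing the faces of degree $2$ changes
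neither $\sigma$ nor the graph distance $d$, and produces a uniform map
with the remaining degrees. So we assume that all nonzero $f_i$ are at
least $2$. Then $\sum_if_i^2\leq2\sigma^2$, and
$f_i\leq\sigma\sqrt{2/i}$.

We take $\bm$ uniform among maps whose faces are numbered, face $i$ having
degree $2f_i$ and one marked corner. This does not affect the law of the
metric space. We let $V$ be the number of vertices, $x_*$ a uniform
vertex, and call $d(x_*,v)$ the \emph{label} of $v$. An \emph{arc} of a
face is a sequence of consecutive edges of its contour. For $i\in\II$, we
parametrize the contour of face $i$ by $\Sp^1$ at constant speed from the
marked corner. After rounding, points and arcs of $\Sp^1$ then define
corners and arcs of this face.

\subsection{Forest encoding}

The bijections of \cite{BDG,JS} encode $(\bm,x_*)$ by a labeled forest.
Its internal vertices are the faces $i\geq2$, and its leaves are the
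vertices other than $x_*$. We only need the following consequences.

\begin{prp}[\cite{Mar1,Mar2}]\label{marz}
\begin{enumerate}
\item[{\rm(a)}] If $\theta_1=0$, then $X$ is a multiple of the Brownian
sphere.
\item[{\rm(b)}] The faces $i\geq2$ and the vertices other than $x_*$ can be
listed with these two properties. First, the word obtained by writing the
number of each face, and a blank for each vertex, is a cyclic shift of a
uniform ordering of its letters. Second, for all $\gamma,\delta>0$ there
is $\beta>0$ such that, whenever $\sigma$ is large enough, with
probability at least $1-\gamma$, any two entries separated by at most a
fraction $\beta$ of the list are within distance $\delta\sqrt\sigma$ in
$\bm$.
\item[{\rm(c)}] Along any given face, the increments of the labels form a
uniform bridge with steps $\pm1$.
\item[{\rm(d)}] If $f_1^2/\sum_{i\geq2}f_i^2\to\infty$, then $\bm$, with
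distance $d/\sqrt{2f_1}$ and the uniform measure on vertices, converges to
the Brownian tree for the Gromov-Hausdorff-Prokhorov topology.
\end{enumerate}
\end{prp}

Parts (a) and (d) are Theorems 2 and 3 of \cite{Mar1}, and (c) is a basic
property of the bijection. The list in (b) is the depth-first order. Its
two properties are the cyclic lemma, and the tightness of the label
process combined with the usual upper bound on distances by labels. Since
tightness holds along every sequence with $\sigma\to\infty$, the
constants in (b) do not depend on the degrees. The same will be true in
Lemmas \ref{spread} and \ref{faces}(a).

\begin{lmm}\label{spread}
For all $\gamma,\delta>0$ there are $c,K_0>0$ such that the following holds
for $\sigma$ large enough. With probability at least $1-\gamma$, every
ball of radius $\delta\sqrt\sigma$ contains at least $cV$ vertices. Also,
if the faces $i\geq2$ are given deterministic weights in $[0,1]$ with sum
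$w\geq K_0$, then with probability at least $1-\gamma$, the faces incident
to every such ball have total weight at least $cw$.
\end{lmm}

\proof Apply Proposition \ref{marz}(b) with $\gamma/2$ and $\delta/2$. Cut
the uniformly ordered word, before the shift, into $J$ blocks of almost
equal lengths. We take $J$ so large that any run occupying a fraction
$\beta$ of the list contains a block. Then, with probability at least
$1-\gamma/2$, each ball meets all the entries of some block. The weight of
a block has mean close to $w/J$ and variance at most its mean. By
Chebyshev's inequality, all blocks have weight at least $w/2J$ with
probability $1-O(J^2/w)$. For vertices, give weight $1$ to each blank, and
note that $V\to\infty$ with $\sigma$. \cq

\subsection{Estimates on faces and cycles}

\begin{lmm}\label{faces}
\begin{enumerate}
\item[{\rm(a)}] For all $\gamma,\delta>0$ there is $\eps>0$ such that, for
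$\sigma$ large enough, with probability at least $1-\gamma$, all arcs of
faces with at most $\eps\sigma$ edges have diameter at most
$\delta\sqrt\sigma$.
\item[{\rm(b)}] Let $A\in\II$, let $I$ be a closed arc of $\Sp^1$ and
$u\in\Sp^1\setminus I$, viewed on the face $A$. Then
$\lim_{\delta\to0}\limsup_n\PP(d(u,I)\leq\delta\sqrt\sigma)=0$.
\item[{\rm(c)}] Let $I,F$ be disjoint closed arcs of $\Sp^1$, viewed on
$A\in\II$, and let $r=o(\sqrt\sigma)$. The probability that $d(x_*,I)$ and
$d(x_*,F)$ are both at most $d(x_*,A)+r$ tends to $0$.
\end{enumerate}
\end{lmm}

\proof (a) Suppose that a short arc contains $u,v$ with
$d(u,v)>\delta\sqrt\sigma$, and that all balls of radius
$\delta\sqrt\sigma/4$ have at least $cV$ vertices. With conditional
probability at least $c$, the vertex $x_*$ lies in such a ball around $u$,
and then the labels oscillate by at least $\delta\sqrt\sigma/2$ on the
arc. Cover face $i$ by $O(1+f_i/\eps\sigma)$ arcs of length
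$l_i=\min(2f_i,2\lceil\eps\sigma\rceil)$, so that every short arc lies in
one of them. The oscillation of a bridge over $l$ steps has sixth moment
$O(l^3)$. Hence some oscillation is that large with probability at most
$$\frac{C}{\delta^6\sigma^3}\sum_i\Big(1+\frac{f_i}{\eps\sigma}\Big)l_i^3
\leq\frac{C'\eps\sigma}{\delta^6\sigma^3}\sum_if_i^2
\leq\frac{2C'\eps}{\delta^6}\, .$$
We conclude by Lemma \ref{spread}.

(b) The rescaled labels along $A$ converge to a Brownian bridge. So, with
probability close to $1$ for small $\delta$, each of the two arcs between
$u$ and $I$ contains a corner with label less than
$d(x_*,u)-\delta\sqrt\sigma$. Join these corners by a chord inside $A$,
and join both to $x_*$ by geodesics. Any path from $u$ to $I$ meets one of
these geodesics, so its length exceeds $\delta\sqrt\sigma$.

(c) A Brownian bridge attains its minimum only once. \cq

Let $x,y$ be two distinct uniform vertices. Puncture the sphere at $x$, at
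$y$ and inside face $1$. Let $2D$ be the least length of a closed path of
$\bm$ freely homotopic to the contour of face $1$. A path visiting $x$ or
$y$ may go round the puncture on either side.

\begin{prp}[\cite{BGM1,BGM2}]\label{bgm}
With $a=f_1$, we have
$\PP(D=k)=2k\binom{2a}{a+k}\big/a\binom{2a}{a}$ for $1\leq k\leq a$.
\end{prp}

Indeed, by the trumpet decomposition \cite[Section 2]{BGM2} and the
formula for tight pairs of pants \cite[Theorem 1.1]{BGM1}, the maps with
$D=k$ have generating function
$\binom{2a}{a+k}R^{a-k}\cdot2k\cdot R^k\,\partial_t\log R$. Here $R$ is the
usual series in the vertex weight $t$ and the face weights. This is
$2k\binom{2a}{a+k}$ times a series that does not depend on $k$, so the law
of $D$ does not depend on the other degrees.

Call \emph{interior} of a simple cycle the side that does not contain face
$1$.

\begin{lmm}\label{neck}
Assume $\theta_1>0$. For all $\gamma,\delta>0$ there is $\eta>0$ such that
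for large $n$, with probability at least $1-\gamma$, each simple cycle of
length at most $\eta\sqrt\sigma$ is within distance $\delta\sqrt\sigma$ of
every vertex in its interior.
\end{lmm}

\proof If a cycle violates this, its interior contains a ball of radius
$\delta\sqrt\sigma/2$. On the event of Lemma \ref{spread}, both $x$ and $y$
fall in that ball with conditional probability at least $c^2/2$, and then
$2D\leq\eta\sqrt\sigma$. By Proposition \ref{bgm},
$\PP(D\leq k)\leq k(k+1)/a$, so the latter event has probability
$O(\eta^2)+o(1)$. \cq

\subsection{A surface representation}\label{surface}

Assume $\theta_1>0$. Let $X_n$ be the metric graph $\bm_n$ with edges of
length $\sigma_n^{-1/2}$, and $\partial_{n,i}:\Sp^1\to X_n$ the contour of
face $i$. Consider the following countable family of random variables in
$[0,\infty]$, where $\delta$ and all arcs of $\Sp^1$ are rational:
\begin{itemize}
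\item the least rescaled length of an arc, or of a cycle, violating the
conclusion of Lemma \ref{faces}(a), or of Lemma \ref{neck}, for the
parameter $\delta$;
\item the diameters and mutual distances of the sets $\partial_{n,i}(I)$,
for $i\in\II$ and closed arcs $I$, and the minimal distance between
$\partial_{n,1}(s)$ and $\partial_{n,1}(t)$ over $|s-t|\geq\delta$;
\item the Hausdorff distance between $X_n$ and the union of the first $k$
contours.
\end{itemize}
By extraction and Skorokhod's theorem, we may assume that $X_n\to X$ and
that all these variables converge, almost surely. Fix a realization. We
embed all $X_n$ and $X$ isometrically in a compact space
\cite[Lemma A.1]{GPW}, hence in a Banach space ${\cal B}$, so that
$X_n\to X$ for the Hausdorff distance. By Lemma \ref{faces}(a) and the
Arzel\`a-Ascoli theorem, we may extract again so that $\partial_{n,i}$
converges uniformly to a curve $\partial_i$ in $X$ for each $i\in\II$.
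Lemmas \ref{spread}--\ref{neck} give, almost surely:
\begin{enumerate}
\item[(P1)] for $i\in\II$, the curve $\partial_i$ is constant on no arc of
$\Sp^1$;
\item[(P2)] for each $\eps>0$ there is a finite set $\II'\subset\II$ such
that, for large $n$, the contours of all faces $i\notin\II'$ have diameter
at most $\eps$;
\item[(P3)] for each $\eps>0$ there is $\eta>0$ such that, for large $n$,
the part of $X_n$ interior to any simple cycle of length at most $\eta$
has diameter at most $\eps$;
\item[(P4)] if $\II$ is infinite, the curves $\partial_i$ have dense union
in $X$.
\end{enumerate}
For (P4), apply Lemma \ref{spread} with weight $1$ on the faces
$2,\ldots,k$.

We now cap the faces. Let $\mathbb{D}$ be the closed unit disk, and set
$h(z)=(1-|z|)(z,1)\in\R^3$. This function vanishes on the unit circle, and
is injective and nonzero inside. For $0\leq\rho\leq1$ and $u\in\Sp^1$, set
$$\Pi_{n,i}(\rho u)=\Big(\rho\,\partial_{n,i}(u)+(1-\rho)\partial_{n,i}(1)\ ,\
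\sqrt{f_{n,i}/\sigma_n}\;h(\rho u)\,e_i\Big)\in{\cal B}\times c_0(\R^3)\, ,$$
where $e_i$ indicates the $i$-th coordinate. For $i\in\II$, define $\Pi_i$
in the same way from $\partial_i$ and $\theta_i$. Let
$$\widehat X_n=X_n\cup\bigcup_i\Pi_{n,i}(\mathbb{D})\, ,\qquad
\widehat X=X\cup\bigcup_{i\in\II}\Pi_i(\mathbb{D})\, .$$
The space $\widehat X_n$ is the cell complex of the map $\bm_n$, so it is
a sphere. We have $\Pi_{n,i}\to\Pi_i$ uniformly for $i\in\II$, and (P2)
also holds for caps in place of contours. Hence $\widehat X$ is compact
and $\widehat X_n\to\widehat X$ for the Hausdorff distance.

\begin{prp}\label{sphere}
Almost surely this convergence is $1$-regular, and $\widehat X$ is
homeomorphic to $\Sp^2$.
\end{prp}

\proof Fix $\eps>0$, and let $n$ be large throughout. By (P1) and (P2), a
face whose contour has small diameter has a cap of small diameter. By
(P3), there is thus $\eta\in(0,\eps)$ such that every simple cycle of
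length at most $\eta$ bounds a disk of diameter at most $\eps$ in
$\widehat X_n$.

Take a loop of $X_n$ of diameter at most $\eta/3$. Joining its vertices to
a base point by geodesics, we decompose it into closed paths of length at
most $\eta$, and these in turn into simple cycles. So the loop is
contractible within distance $2\eps$ of itself.

Choose a finite set $\II'\subset\II$ outside of which all caps have
diameter at most $\eta/10$. Choose $\rho_0<1$ such that, in the caps
$i\in\II'$, the radial projection of $\{|z|\geq\rho_0\}$ to the boundary
moves points by at most $\eta/10$. Now take a loop of $\widehat X_n$ of
diameter at most $\delta$, with $\delta$ small.

If it meets $\Pi_{n,i}(\{|z|\leq\rho_0\})$ for some $i\in\II'$, then its
$i$-th coordinate stays away from $0$. The function $h^{-1}$ is uniformly
continuous near $h(\{|z|\leq\rho_0\})$, and the maps $\Pi_{n,i}$ are
equicontinuous. So the loop lies in the image of a small round disk, and
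this image has diameter at most $\eps$.

Otherwise we push the loop into $X_n$, radially in the caps $i\in\II'$ and
by cellular approximation in the others. Points move by at most $\eta/10$.
The new loop has diameter at most $\delta+\eta/5\leq\eta/3$, and was
treated above.

The same two cases apply to a pair of close points, with a geodesic of
$X_n$ in the second case. The convergence is therefore $1$-regular. As
$\widehat X$ contains a cap, it is not a point, and Theorem \ref{why1}
applies. \cq

\subsection{Peeling estimates}

We recall the peeling process \cite{Bud,Cur}, started from a face $A$ and
directed towards $x_*$. At each step, the explored map has one
\emph{hole}, a simple face of degree $2p$. One recovers $\bm$ by gluing
into the hole a map $H$ with a boundary of length $2p$, which contains
$x_*$. We let $S$ be the set of inner faces of $H$, and
$N=p+\sum_{i\in S}f_i$ its number of edges. Initially the explored map is
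the polygon $A$. We think of the boundary of the hole as running from left
to right.

A step consists in choosing a boundary edge $e$, as a function of the
past, and looking behind it. Either a face of $S$ is \emph{discovered} and
attached to $e$, or $e$ is glued to another boundary edge $e'$. In the
second case the hole splits into two vertex-disjoint \emph{lobes}, on the
left and on the right of $e$. The lobe not containing $x_*$ is
\emph{swallowed}, that is, its content is added to the explored map. Given
the past, $(H,x_*)$ is a uniform pointed map with boundary length $2p$ and
inner faces $S$. Likewise, the content of each lobe is uniform given its
perimeter and its faces.

Let $g(k)$ be the conditional probability that a lobe of perimeter $2k$ is
swallowed on the right of $e$. It is the same on the left. Set
$$\Psi(k)=\frac pk+\sum_{i\in S}\min\Big(\frac{f_i}k,\frac{f_i^2}{k^2}\Big)\, .$$
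In this subsection, the constants implicit in $\lesssim$ and $\asymp$ are
universal.

\begin{lmm}\label{rates}
For $p\geq3$ and $1\leq k\leq p-1$,
\begin{equation}\label{gup}
\frac1{N\sqrt p}\lesssim g(k)\lesssim
\sqrt{\frac{p}{k(p-k)}}\;\frac{\Psi(k)}N\, ,
\end{equation}
and if moreover $k\leq(p-1)/2$,
\begin{equation}\label{glow}
g(k)\gtrsim\frac{\Psi(k)}{N\sqrt k}\, .
\end{equation}
A given face $i\in S$ is discovered or swallowed with conditional
probability $\lesssim(1+f_i/p)(\sqrt{f_i}+\sqrt p)/N$.
\end{lmm}

\proof Let $\Phi(p,S)=p\,(N-1)!/(N-\#S)!$, with $\Phi(0,\emptyset)=1$. This
is the number of plane forests with $p$ trees whose internal vertices are
indexed by $S$, vertex $i$ having $f_i$ children. Such a forest has $N$
vertices and $N-\#S$ leaves, while $H$ has $N-\#S+1$ vertices. By Tutte's
formula \cite{Tut}, the number of possible pairs $(H,x_*)$ is
$$\binom{2p}p\Phi(p,S)\prod_{i\in S}f_i\binom{2f_i}{f_i}\, .$$
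Put $b(k)=\binom{2k}k\binom{2p-2k-2}{p-k-1}/\binom{2p}p\asymp
\sqrt{p/((k+1)(p-k))}$. It follows that
\begin{equation}\label{gexact}
g(k)=\frac{b(k)}{\Phi(p,S)}\sum_{S'\subset S}
\frac{\Phi(k,S')}{V(k,S')}\,\Phi(p-k-1,S\setminus S')\, ,
\end{equation}
where $V(k,S')$ is one plus the number of leaves of a forest counted by
$\Phi(k,S')$.

We begin with the last assertion. We have
$\Phi(p+f_i-1,S\setminus\{i\})/\Phi(p,S)=(p+f_i-1)/(p(N-1))$. Face $i$ is
discovered with probability equal to this ratio times
$2\binom{2p+2f_i-2}{p+f_i-1}/\binom{2p}p\binom{2f_i}{f_i}\lesssim\sqrt{f_i}$.
If $i\in S'$, then
$$\frac{\Phi(k,S')}{V(k,S')}=\frac k{k+f_i}\,\Phi(k+f_i,S'\setminus\{i\})\, .$$
By concatenation of forests, the terms of (\ref{gexact}) with $i\in S'$
thus add up to at most $b(k)$ times the same ratio. As
$\sum_kb(k)\lesssim\sqrt p$, the assertion follows.

Now take a uniform forest with $q=p-1$ trees and internal vertices $S$. It
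has $N'=N-1$ vertices. Let $T_k$ be the total size of its first $k$ trees.
At least half of the vertices of each tree are leaves, and
$\Phi(p-1,S)\asymp\Phi(p,S)$. So (\ref{gexact}) gives
$g(k)\asymp b(k)\,\EE[1/T_k]$. The lower bound in (\ref{gup}) follows from
$T_k\leq N$. It remains to compare $\EE[1/T_k]$ with $\Psi(k)/N$.

Let $\xi_1,\ldots,\xi_{N'}$ be the numbers $f_i-1$, $i\in S$, together with
a $-1$ for each leaf. Let $Y$ be the walk that takes these steps in uniform
random order, and $\tau_k$ its hitting time of $-k$. By the cyclic lemma,
for $k<q$ and $m<N'$,
\begin{equation}\label{cyc}
\PP(T_k=m)=\frac{q-k}q\,\frac{N'}{N'-m}\,\PP(\tau_k=m)\, ,\qquad
\PP(\tau_k=m)=\frac km\,\PP(Y_m=-k)\, .
\end{equation}
Set
$$\psi(\lambda)=\sum_j(e^{-\lambda\xi_j}-1)
=\lambda q+\sum_j(e^{-\lambda\xi_j}-1+\lambda\xi_j)\, .$$
We have $e^{-x}-1+x\asymp\min(x,x^2)$ for $x\geq0$, and there are at most
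$k^2\Psi(k)$ leaves. Therefore
\begin{equation}\label{psi}
\psi(1/k)\asymp\Psi(k)\, ,\qquad
\psi(\mu/k)\lesssim\mu^2e^{\mu/k}\,\Psi(k)\quad(\mu\geq1)\, .
\end{equation}

\emph{Upper bound.} If $k<8$ then $\Psi(k)\asymp N$ and there is nothing to
prove. Otherwise let $l=\lfloor k/2\rfloor\geq4$ and $\Psi=\Psi(l)$, so that
$1\leq\Psi\asymp\Psi(k)$. Averaging (\ref{cyc}) over $j\in[l,2l)$, for which
$T_j\leq T_k$, we get
$$\EE[1/T_k]\leq\frac2{N'}+4\sum_{m\leq N'/2}\frac{\PP(Y_m\leq-l)}{m^2}\, .$$
Hoeffding's comparison with sampling with replacement
\cite[Theorem 4]{Hoe} and (\ref{psi}) give, for $\mu\geq1$,
$$\PP(Y_m\leq-l)\leq\exp\big(-\mu+m\psi(\mu/l)/N'\big)
\leq\exp\big(-\mu+Ce^{\mu/2}m\Psi/N'\big)\, .$$
For $m\leq N'/2\Psi$ we take $e^{\mu/2}=N'/m\Psi$, and find
$\PP(Y_m\leq-l)\lesssim(m\Psi/N')^2$. For larger $m$ we bound the
probability by $1$. Summing gives $\EE[1/T_k]\lesssim\Psi/N$.

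\emph{Lower bound.} If $k\leq q/2$, then
$\EE[1/T_k]\geq\frac12\EE[1/\tau_k]$ by (\ref{cyc}). Order the steps by
independent uniform times $U_j\in[0,1]$, and let
$$Z=\exp\Big(-\frac1k\sum_j\xi_j{\bf 1}_{\{U_j\leq t\}}\Big)\, .$$
With $y_j=e^{-\xi_j/k}-1$, we have $\EE Z=\prod_j(1+ty_j)$, as well as
$\sum_jy_j=\psi(1/k)$ and $\sum_jy_j^2\lesssim\psi(1/k)$. Hence
$\EE Z\geq e^{t\psi(1/k)/2}$ when $t$ is less than a universal $t_0$. Also
$\EE Z^2\leq e^{t\psi(2/k)}$. Take $t=4/\psi(1/k)$. We may assume
$t<t_0$, since otherwise $\Psi(k)\lesssim1$ and $T_k\leq N$ is enough. By
(\ref{psi}) and the Paley-Zygmund inequality, $Z\geq e^2/2>e$ with
probability bounded below. On this event
$\tau_k\leq\#\{j:U_j\leq t\}$, a variable of mean $tN'$. By Markov's
inequality, $\tau_k\lesssim tN'$ with probability bounded below. Thus
$\EE[1/\tau_k]\gtrsim\Psi(k)/N$. \cq

The exponent $3/2$ comes from the estimate
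\begin{equation}\label{threehalves}
\sum_{k\geq l}\sqrt k\,\min\Big(\frac fk,\frac{f^2}{k^2}\Big)\asymp
\min\Big(f^{3/2},\frac{f^2}{\sqrt l}\Big)\qquad(f,l\geq1)\, .
\end{equation}
By Lemma \ref{rates}, sums of this kind measure the speed at which
swallowing removes edges from the boundary.

\section{Proof of Theorem \ref{main}}

From now on, implicit constants may depend on $(\theta_i)$ and on the faces
$A,B$ under consideration.

\subsection{The dilute case}

\begin{prp}\label{dilute}
Assume that $\theta_0>0$ or $\sum_i\theta_i^{3/2}=\infty$. Let $A\in\II$,
and let $I,F$ be disjoint closed arcs of $\Sp^1$, viewed on $A$, with $F$
longer than a half-circle. Let $B\in\II\setminus\{A\}$, if there is one.
Then for every sequence $r=o(\sqrt\sigma)$,
$$\PP\big(d(I,F\cup B)\leq r\big)\longrightarrow0\, .$$
\end{prp}

If $\II=\{A\}$, every mention of $B$ is to be ignored.

The idea is to explore the $r$-neighborhood of $I$ from left to right. Each
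step has a chance of order $\sqrt\sigma/N$ of a macroscopic event, such as
finding $B$. Each step also swallows edges of $A$ or of other large faces,
at a rate that is larger by a diverging factor. Since there are only
$O(\sigma)$ such edges, the exploration should end before any macroscopic
event. The difficulty is that the peeled edge could be separated from the
large faces by a long stretch of boundary of small diameter. We show that
this would force the labels on $A$ to have two minima.

We now describe the exploration. Write $a=f_A$, and let $v_1,v_2,\ldots$ be
the corners of $I$ from left to right. Stage $j$ lasts as long as some
vertex of the boundary of the hole is within distance $r$ of $v_j$ in the
explored map. At each step of this stage, we choose a boundary vertex $w$
closest to $v_j$ in the explored map, and peel the edge $e$ immediately to
the left of $w$. At the end of stage $j$, every vertex of $H$ is at
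distance more than $r$ from $v_j$ in $\bm$.

Call a boundary vertex a \emph{junction} if it is $v_1$ or an endpoint of an
edge peeled earlier. The following facts are checked by induction on the
steps.
\begin{enumerate}
\item[(J1)] A boundary vertex that is not a junction has degree $2$ in the
explored map. So a boundary arc with no junction in its interior is an arc
of a single face, and a path of $\bm$ can leave $H$ only at a junction.
\item[(J2)] The vertex $w$ is a junction. Indeed, if $w\neq v_j$ this
follows from (J1) and minimality. If $w=v_j$ with $j>1$, the edge
$v_{j-1}v_j$ has already left the boundary.
\item[(J3)] During stage $j$, each junction is within distance $r+1$ of some
$v_i$, $i\leq j$, in the explored map.
\item[(J4)] The edges of $A$ that remain on the boundary form a single arc
$P$. Its endpoints are junctions, and its other vertices are not.
\end{enumerate}
We will only make steps when $F\subset P$, so that $p\geq a/2$. The
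\emph{window} $W$ is the boundary arc going rightwards from $w$ to the left
endpoint of $P$. It may be reduced to a vertex.

\begin{lmm}\label{window}
For $n$ large, at any step of stage $j$, all junctions of $W$ are within
distance $2r+1$ of $v_j$.
\end{lmm}

\proof Let $y$ be a junction of $W$, and take a path of length at most $r+1$
from $v_i$ to $y$ as in (J3). We may assume $i<j$. Draw a Jordan curve as
follows: go from $v_j$ to $w$ along a geodesic of the explored map, then
through the hole to the middle edge of $F$, across this edge, and through
$A$ back to $v_j$. This curve separates the corner $v_i$ of $A$ from the
corner $y$ of the hole. The path from $v_i$ to $y$ is too short to use the
middle edge of $F$, whose inner vertices have degree $2$. So it meets the
geodesic from $v_j$ to $w$, which has length at most $r$. \cq

Fix $\eps,L,K>0$ and $0<10\lambda'<\lambda<\theta_A/100$. Set
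$\ell=\lfloor\lambda\sigma\rfloor$ and $\ell'=\lfloor\lambda'\sigma\rfloor$.
A state is \emph{regular} if $F\subset P$, $B\in S$, $p\leq L\sigma$, and
\begin{equation}\label{rich}
\sum_{\ell\leq k\leq a/8}\sqrt k\,\Psi(k)\geq K\sigma^{3/2}\, ,\qquad
\sum_{\ell'\leq k\leq\ell/4}\sqrt k\,\Psi(k)\geq K\sigma^{5/2}/\ell\, .
\end{equation}
A step is an \emph{accident} if it discovers or swallows $B$, or swallows a
lobe of perimeter at least $2\eps\sigma$. We stop at the end of the last
stage, after an accident, or upon reaching a state that is not regular,
whichever comes first. Let $\TT$ be the sum of $\sqrt\sigma/N$ over all the
steps performed.

\begin{lmm}\label{clock}
We have $\limsup_n\EE\,\TT\lesssim1/K$, where the implicit constant does not
depend on $\eps,L,K,\lambda,\lambda'$.
\end{lmm}

\proof Say that a step has type 3 if $W$ contains a junction separated from
both ends of $W$ by at least $\ell'$ edges. Otherwise it has type 1 if $W$
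has at most $\ell$ edges, and type 2 if it has more. Split
$\TT=\TT_1+\TT_2+\TT_3$ accordingly.

At a step of type 1, swallowing a lobe of perimeter $2k$ on the right, with
$\ell\leq k\leq a/8$, removes at least $k$ edges of $A$ from the boundary.
By (\ref{glow}) and (\ref{rich}), the expected number of edges of $A$
removed is $\gtrsim K\sigma^{3/2}/N$. At most $2a$ are ever removed, so
$\EE\,\TT_1\lesssim1/K$.

At a step of type 2, the window deprived of $\ell'$ edges at each end is an
arc of one face, by (J1). This face has degree at least $\ell/2$.
Swallowing a lobe of perimeter $2k$ on the right, with
$\ell'\leq k\leq\ell/4$, removes at least $k$ of its edges from the
boundary. The expected number removed is thus
$\gtrsim K\sigma^{5/2}/\ell N$. The degrees of all faces of degree at least
$\ell/2$ sum to at most $8\sum_if_i^2/\ell\leq16\sigma^2/\ell$. So
$\EE\,\TT_2\lesssim1/K$.

Consider a step of type 3 in stage $j$, and choose a junction $y$ as in the
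definition. Let ${\cal E}$ be the event that:
\begin{itemize}
\item $e$ is glued to an edge of $F$ and the left lobe is swallowed, so that
the boundary of the new map $H$ consists of $W$ followed by an initial arc
$P'$ of $P$;
\item in this map $H$, the vertex $y$ is at least as close to $x_*$ as every
vertex of $P'$.
\end{itemize}
The first condition allows $\gtrsim a$ values of $k$. By (\ref{gup}), it has
conditional probability $\gtrsim\sqrt{\sigma/L}/N$. Given it, the distances
to $x_*$ in $H$, read along the boundary from $y$, form a uniform bridge by
Proposition \ref{marz}(c). This bridge has length between $2\ell'$ and
$2L\sigma$. With probability bounded below in terms of $\lambda'$ and $L$,
it stays above its initial value except during its first and last $\ell'$
steps, which implies the second condition. So ${\cal E}$ has conditional
probability at least $c(\lambda',L)\sqrt\sigma/N$.

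Assume that ${\cal E}$ occurs, and follow a geodesic of $\bm$ from $x_*$ to
the face $A$. By (J1) and (J4), it stays in $H$ until it reaches either a
junction of $W$ or a vertex of $P'$, and it does reach one. In the second
case, $d(x_*,y)\leq d(x_*,A)$. In both cases, Lemma \ref{window} gives
$$d(x_*,v_j)\leq d(x_*,A)+2r+1\, .$$
Moreover $w$ has been identified with a vertex of $F$, so that
$d(x_*,F)\leq d(x_*,A)+3r+1$. By Lemma \ref{faces}(c), these two
inequalities hold together with probability $o(1)$. The event ${\cal E}$
occurs at one step at most, since it stops the exploration. Hence
$c(\lambda',L)\,\EE\,\TT_3=o(1)$. \cq

\noindent{\bf Proof of Proposition \ref{dilute}. }
Fix $\gamma>0$, and let $u_+,u_-$ be the endpoints of $F$. By Lemmas
\ref{spread} and \ref{faces}, we can choose $\delta<1/2$, then
$\eps<\theta_A/3$ and $c>0$, so that each of the following events has
probability at least $1-\gamma$ for large $n$:
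\begin{enumerate}
\item[(G1)] $d(u_\pm,I)\geq4\delta\sqrt\sigma$;
\item[(G2)] all arcs of faces with at most $3\eps\sigma$ edges have diameter
at most $\delta\sqrt\sigma$;
\item[(G3)] the ball $O$ of radius $\delta\sqrt\sigma$ around $u_+$ has at
least $cV$ vertices.
\end{enumerate}
Let $L$ and $K$ be arbitrary for now. For every $y>0$, our assumption on
$(\theta_i)$ gives
\begin{equation}\label{div}
\lim_{x\to0}\ \liminf_{n\to\infty}\ \sigma^{-3/2}\sum_i\
\sum_{x\sigma\leq k\leq y\sigma}\sqrt k\,
\min\Big(\frac{f_i}k,\frac{f_i^2}{k^2}\Big)=\infty\, .
\end{equation}
Indeed, the lower limit is at least
$\int_x^y\sqrt t\,\big(\theta_0^2t^{-2}+\sum_i\min(\theta_i/t,\theta_i^2/t^2)\big)dt$.
By (\ref{threehalves}), the contribution of each face to (\ref{div}) is
bounded by a universal constant. So we may discard the boundedly many faces
of degree more than $3\eps\sigma$, and use the other contributions, divided
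by this constant, as weights in Lemma \ref{spread}. Choosing $\lambda$ and
then $\lambda'$ small enough, we obtain with probability at least
$1-2\gamma$:
\begin{enumerate}
\item[(G4)] the inequalities (\ref{rich}) hold whenever $S$ contains all
faces of degree at most $3\eps\sigma$ incident to $O$.
\end{enumerate}

Assume that (G1)--(G4) hold and that no accident occurs. We claim that
$F\subset P$ at all times. By (J3) and (G1), the vertices $u_\pm$ are not
junctions, so the peeled edge is never in $F$. Suppose that an edge of $F$
is swallowed or glued to $e$. As the swallowed lobe has perimeter less than
$2\eps\sigma$, one of $u_\pm$ is joined to an endpoint of $P$ by an arc of
$A$ with at most $3\eps\sigma$ edges. This contradicts (J3), (G1) and (G2).

The ball $O$ contains no junction, and its center lies in $H$. By (J1), it is
contained in $H$, together with the geodesics from its center. A face of
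degree at most $3\eps\sigma$ incident to $O$ has therefore not been
swallowed. Nor has it been discovered, for it would then be within distance
$r+1$ of $I$, against (G1) and (G2). So (\ref{rich}) holds at all times.

Thus the exploration either completes its last stage with $F\subset P$ and
$B\in S$, in which case $d(I,F\cup B)>r$, or stops because $p>L\sigma$. In
the latter case $H$ contains the set $O$, which has diameter at most
$\sqrt\sigma$ in $H$ and carries a fraction at least $c$ of its vertices. At
this stopping time $H$ is uniform given $p$ and $S$. The mass measure of the
Brownian tree has no atom, so Proposition \ref{marz}(d) shows that this has
probability at most $\gamma$ for large $n$, if $L$ is large enough in terms
of $c$ and $\gamma$. We fix such an $L$.

Finally, $\Psi(k)\leq p/k+2\sigma^2/k^2$. By Lemma \ref{rates}, each step is
an accident with conditional probability at most $C(\eps,L)\sqrt\sigma/N$.
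With Lemma \ref{clock}, we obtain
$$\limsup_n\PP\big(d(I,F\cup B)\leq r\big)\leq6\gamma+C'(\eps,L)/K\, .$$
Let $K\to\infty$, and then $\gamma\to0$. \cq

\subsection{The dense case}

\begin{prp}\label{dense}
Assume that $\theta_0=0$ and $\sum_i\theta_i^{3/2}<\infty$. There is a
constant $C$ such that the following holds for all small $\delta>0$ and all
$\eta>0$. With probability at least $1-C\sqrt\delta-o(1)$, face $1$ has two
corners at distance at least $\delta\sigma$ along its contour and at most
$\eta\sqrt\sigma$ in $\bm$.
\end{prp}

Here we keep the peeled edge at a small macroscopic offset from the edges of
face $1$, which shields them from microscopic swallowings. They are then
removed so slowly that a macroscopic gluing happens first.

\medskip

\proof Let $A$ be face $1$ and $a=f_1$; note that $\theta_1>0$. Take
$0<\eps<\delta<\theta_1/100$, and set $\ell=\lfloor\eps\sigma\rfloor$. Let
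$F$ be the arc of $A$ with $a$ edges opposite to the marked corner. We
maintain a corner $\varphi$ of $A$, initially the marked one. The arc $P$ of
$A$ going rightwards from $\varphi$ to the far end of $F$ will always lie on
the boundary of the hole, so that $p\geq a/2$. At each step, let $e$ be the
boundary edge on the left of $\varphi$ that is separated from it by exactly
$\ell$ edges. If $e\in P$, we stop and declare a \emph{success}. Otherwise we
peel $e$, and apply the first relevant rule below.
\begin{itemize}
\item If $e$ is glued to an edge of $P$ at least $\delta\sigma$ edges after
$\varphi$, we stop and declare a success.
\item If a lobe containing $F$ is swallowed, we stop and declare a
\emph{failure}.
\item If $e$ is glued to an edge $e'$ of $P$, we move $\varphi$ to the right
endpoint of $e'$. If its total displacement now exceeds $a/4$, we stop and
declare a failure.
\end{itemize}
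In all other cases, $P$ stays on the boundary and we continue. The procedure
stops, since $\bm$ is finite.

Set $s=p/(N\sqrt{\delta\sigma})$. Swallowing a lobe of perimeter $2k$ on the
right, with $\delta\sigma\leq k\leq2\delta\sigma$, is a success. By
(\ref{glow}) and $\Psi(k)\geq p/k$, each step is thus a success with
conditional probability $\gtrsim s$. Hence the sum of $s$ over all steps has
expectation $\lesssim1$.

For $k\geq a/2$ we have $\Psi(k)\leq p/k+2\sigma^2/k^2\lesssim p/k$. By
(\ref{gup}), a lobe containing $F$ is swallowed with conditional probability
$$\lesssim\frac1N\sum_{a/2\leq k<p}\frac{p^{3/2}}{k^{3/2}\sqrt{p-k}}
\lesssim\frac p{N\sqrt\sigma}=\sqrt\delta\,s\, .$$
Next, $\varphi$ moves only when a lobe of perimeter $2k$ with
$\ell/2\leq k\leq\delta\sigma$ is swallowed on the right, and then by at
most $2k+1$. By (\ref{gup}) and (\ref{threehalves}), its expected
displacement at a step is
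$$\lesssim\frac1N\sum_{\ell/2\leq k\leq\delta\sigma}\sqrt k\,\Psi(k)
\lesssim\frac1N\Big(p\sqrt{\delta\sigma}+
\sum_i\min\big(f_i^{3/2},f_i^2/\sqrt\ell\,\big)\Big)\, .$$
Since $\theta_0=0$, we have
$\lim_{m\to\infty}\limsup_n\sigma^{-2}\sum_{i>m}f_i^2=0$. For each fixed
$\eps$, the last sum is therefore at most
$(\sum_i\theta_i^{3/2}+o(1))\sigma^{3/2}$. So the expected displacement is
$\lesssim\sqrt\delta\,\sigma s$ for large $n$, with a constant that does not
depend on $\eps$. Summing over the steps and using Markov's inequality, we
find that a failure has probability $\lesssim\sqrt\delta$.

Upon success, there is a corner of $A$ at contour distance at least
$\delta\sigma$ from $\varphi$ that is joined to $\varphi$ by a known arc of
$\ell$ edges on the boundary of a map $H'$. This map is $H$ if $e\in P$, and
the content of the right lobe otherwise. In both cases $H'$ is uniform given
its degrees, and its perimeter lies between $\delta\sigma$ and $4a$. Its own
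parameter $\sigma$ is thus between $\delta\sigma/3$ and a constant times
$\sigma$. By Lemma \ref{faces}(a) applied to $H'$, the arc has diameter at
most $\eta\sqrt\sigma$ with conditional probability at least
$1-\sqrt\delta$, if $\eps$ is small enough. \cq

\subsection{Conclusion}

If $\theta_1=0$, then $\theta_0=1$ and $X$ is a sphere, by Proposition
\ref{marz}(a) and \cite{LGP}. So assume $\theta_1>0$, and use the notation
of Sect.\ \ref{surface}. Let $U_i$ be the image of the open unit disk under
$\Pi_i$. This is the set of points of $\widehat X$ with nonzero $i$-th
coordinate. The sets $U_i$ are thus disjoint open disks, and
$X=\widehat X\setminus\bigcup_{i\in\II}U_i$. Proposition \ref{sphere} gives
(i).

Under the assumption of (ii), apply Proposition \ref{dilute} to all
$A,B\in\II$ and all rational arcs. Almost surely, the curves $\partial_i$ are
injective and pairwise disjoint. The $U_i$ are then Jordan domains with
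disjoint closures in the sphere $\widehat X$. If $\II$ is finite, $X$ is a
sphere with $\#\II$ holes, by the Schoenflies theorem. If $\II$ is infinite,
the diameters of the $U_i$ tend to $0$ by (P2), and their union is dense by
(P4). Theorem \ref{why2} shows that $X$ is a Sierpi\'nski carpet.

Under the assumption of (iii), let $\eta\to0$ and then $\delta\to0$ in
Proposition \ref{dense}. Almost surely there are $s\neq t$ with
$\partial_1(s)=\partial_1(t)=:x$. The image under $\Pi_1$ of the chord
$[s,t]$ is a Jordan curve $\Gamma$ of $\widehat X$ that meets $X$ only at
$x$. Both sides of $\Gamma$ accumulate at each of its points, so the two
components of $U_1\setminus\Gamma$ lie on different sides. By (P1), the
closure of each of them contains a point of $X\setminus\{x\}$. Hence
$X\setminus\{x\}$ meets both sides of $\Gamma$, and is disconnected. \cq

\end{document}
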